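\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Li}{\mathrm{Li}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Asymptotic Expansions of Quantum Invariants
from the Modular Quantum Dilogarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A finite $q$-hypergeometric sum in any number of variables, taken at
$q=e^{2\pi i/N}$, is shown to obey a linear difference equation in $N$
itself, with coefficients holomorphic at $N=\infty$ and a diagonalizable
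leading term. The evolution operator is built from the modular quantum
dilogarithm with nearly equal periods. Consequently the Kashaev invariant of
every link and the $SU(2)$ Witten--Reshetikhin--Turaev invariant of every
closed 3-manifold have complete asymptotic expansions with finitely many
exponentials. Their growth rates are volumes of elements of the Bloch group
of $\overline{\Qq}$.
\end{abstract}

\tableofcontents

\section{Motivation}

Write $\ee(x)=e^{2\pi ix}$ and $(q)_n=(1-q)\cdots(1-q^n)$. Kashaev
\cite{Ka} observed that the sum
\begin{equation*}
 \sum_{n=0}^{N-1}|(q)_n|^2,\qquad q=\ee(1/N),
\end{equation*}
which is his invariant of the figure-eight knot, grows exponentially at a
rate given by the hyperbolic volume. It belongs to the following class. Fix
an integer $k\geq1$, let $N$ run through a residue class prime to $k$, and
put
\begin{equation*}
 X=N/k,\qquad h=1/X,\qquad q^x=\ee(x/X).
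\end{equation*}
Thus $X$ moves in steps of $1$. Consider
\begin{equation}\label{sum}
 a(X)=\sum_{n\in\Zz^r,\ (n,N)\in\mathcal C}q^{Q(n,N)}
 \prod_i (q)_{L_i(n,N)}^{\,d_i}.
\end{equation}
Here $\mathcal C$ is a rational polyhedron with bounded slices $N=$ const,
$Q$ is a rational polynomial of total degree at most two, the $d_i$ are
integers, and the $L_i$ are affine forms with integer coefficients such that
$0\leq L_i<N$ on $\mathcal C$.

The $R$-matrix state sums \cite{KM,MM,GL} express the following invariants
through finitely many sums (\ref{sum}), with coefficients of the form
$X^{\alpha}\ee(\beta X)g(h)$, where $\alpha,\beta\in\Qq$ and $g$ is
meromorphic at $0$:

\smallskip
(a) the Kashaev invariant of any link ($k=1$);

(b) the $SU(2)$ Witten--Reshetikhin--Turaev invariant of any closed oriented
3-manifold ($k=1$).

\smallskip\noindent
The formula for the $6j$-symbol does the same for

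\smallskip
(c) the Turaev--Viro invariant of any compact 3-manifold at the root of
unity of Chen and Yang \cite{CY} ($k=2$).

\smallskip
Witten's functional integral \cite{Wi} predicts that such a sequence is a
finite sum of exponentials multiplied by asymptotic series, and that the
exponents are Chern--Simons invariants of flat connections. The volume
conjecture \cite{Ka,MM} names the largest exponential in case (a).
Garoufalidis \cite{G1,G2} conjectured that the generating series continue
analytically with finitely many singular points, given by the Bloch group,
and that this is a general property of $q$-hypergeometric sums.

As far as we know, even the existence of an asymptotic expansion has been
established only for special families. Examples are lens spaces and torus
bundles \cite{Je}, mapping tori of finite order \cite{An}, Seifert homology
spheres \cite{AHL}, surgeries on the figure-eight knot \cite{CM}, and the
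knots accessible to Ohtsuki's method \cite{Oh}. That method requires a
suitable contour through a nondegenerate saddle point. In general the saddle
points may be degenerate, non-isolated or at infinity. This leaves two
questions.

1. What makes the number of exponentials finite?

2. What excludes other kinds of growth, such as $e^{c\sqrt N}$?

Our answer to the first question uses the modular quantum dilogarithm. In
\cite{F2} Faddeev employs it to make sense of the $q$-exponential for
$|q|=1$, roots of unity included. It also compares two \emph{different}
roots of unity. The ratio of the values of $(q)_n$ at $\ee(1/N)$ and at
$\ee(1/(N+1))$ is a modular quantum dilogarithm with periods $N$ and $N+1$.
After rescaling the periods are $1$ and $1+1/N$, so this ratio is holomorphic
at $N=\infty$. We show that this property survives the summation.

Call a sequence $a(X)$ \emph{regular} if for large $X$
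\begin{equation}\label{system}
 a(X)=b(h)\,x(X),\qquad x(X-1)=B(h)\,x(X).
\end{equation}
Here $x$ is a column of sequences, $b$ is a row meromorphic at $h=0$, the
matrix $B$ is holomorphic at $h=0$, and $B(0)$ is invertible and
diagonalizable. The last condition answers the second question.

\begin{theorem}\label{T1}
Every sum (\ref{sum}) is regular. So are the invariants (a), (b), (c).
\end{theorem}

Let $D(x)=\IM\Li_2(x)+\arg(1-x)\ln|x|$ be the Bloch--Wigner function. By a
\emph{Bloch volume} we mean a number $\sum n_iD(x_i)$, where $n_i\in\Zz$, the
$x_i\neq0,1$ are algebraic, and $\sum n_i\,x_i\wedge(1-x_i)=0$ in
$\bigwedge^2\overline{\Qq}^{\times}\otimes\Qq$.

\begin{theorem}\label{T2}
Let $a(X)$ be a sum (\ref{sum}) or one of the invariants (a), (b), (c). There
is a finite set $\mathcal E\subset\Cc^\times$ with the following properties.

1. For large $X$ one has $a(X)=\sum_{\lambda\in\mathcal E}\lambda^X
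f_\lambda(X)$. Each $f_\lambda$ either vanishes identically or has a nonzero
asymptotic expansion
\begin{equation}\label{nilsson}
 f_\lambda(X)\sim\sum_{\alpha,j}X^{\alpha}(\ln X)^j
 \sum_{n=0}^\infty c_{\alpha,j,n}X^{-n},
\end{equation}
where $(\alpha,j)$ runs through a finite subset of $\Cc\times\Zz_{\geq0}$.

2. For each $\lambda\in\mathcal E$ the number $2\pi\ln|\lambda|$ is a Bloch
volume. So is
\begin{equation*}
 \limsup_{X\to\infty}\frac{2\pi}{X}\ln|a(X)|,
\end{equation*}
unless $a(X)=0$ for all large $X$.

3. For large $X_0$ the series $\sum_{n\geq0}a(X_0+n)z^n$ continues
analytically along every path which avoids $0$ and the points $1/\lambda$,
$\lambda\in\mathcal E$.
\end{theorem}

No hyperbolicity or nondegeneracy is assumed. The theorem gives the existence
of the expansions and of the analytic continuation. It does not identify
$\mathcal E$ with a set of Chern--Simons invariants; we return to this in the
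Conclusion.

The closest earlier work is the theory of quantum modular forms. Garoufalidis
and Zagier \cite{GZ} conjecture that certain matrices of sums (\ref{sum}),
taken at two points related by $SL_2(\Zz)$, differ by a holomorphic factor.
For a parabolic element this would be an equation of type (\ref{system}).
According to \cite{GRW}, where such cocycles are constructed for
one-dimensional integrals, the conjecture is known for only a few manifolds.
Our integrals are the lens space integrals of Dimofte \cite{Di}. We evaluate
them by a many-variable form of the residue lemma of Garoufalidis and Kashaev
\cite{GK}; a related one-variable argument is used in \cite{RW}. The
diagonalizability of $B(0)$ is proved by reduction at large primes, an idea
taken from Katz's proof of the monodromy theorem \cite{Kz}.

\section{Modular quantum dilogarithm}

It is convenient to have real periods. In terms of the function $\gamma(z)$
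of \cite{F2}, with $2\omega=i\omega_2$ and $2\omega'=i\omega_1$, we put
\begin{equation*}
 \Phi(z|\omega_1,\omega_2)=1/\gamma(\omega+\omega'-iz),\qquad
 \omega_1\omega_2=1,
\end{equation*}
and extend $\Phi$ as a homogeneous function of degree zero. It is meromorphic
in all three variables when the periods are near the positive axis.
Properties 1--3 below are standard \cite{F1,F2,AK}.

1. The functional equations
\begin{equation}\label{fe}
 \Phi(z+\omega_1)=(1-\ee(z/\omega_2))\Phi(z),\qquad
 \Phi(z+\omega_2)=(1-\ee(z/\omega_1))\Phi(z).
\end{equation}

2. Zeros and poles. Counted with multiplicity, they lie at
$m\omega_1+n\omega_2$, with $m,n\geq1$ for the zeros and $m,n\leq0$ for the
poles.

3. Asymptotics. One has $\Phi(z)\to1$ in a sector around the positive
imaginary axis, locally uniformly in the periods. The opposite sector is
covered by the inversion formula
\begin{equation}\label{inv}
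 \Phi(z)\Phi(\omega_1+\omega_2-z)=\mathrm{const}\cdot
 \ee\Bigl(\frac{(z-\frac12(\omega_1+\omega_2))^2}{2\omega_1\omega_2}\Bigr).
\end{equation}

4. Interpolation of $(q)_n$. The function
$[z]_X=\Phi(z+1|1,X)/\Phi(1|1,X)$ satisfies
\begin{equation}\label{shifts}
 \frac{[z+1]_X}{[z]_X}=1-q^{z+1},\quad
 \frac{[z+X]_X}{[z]_X}=1-\ee(z),\quad
 \frac{[z+N]_X}{[z]_X}=1-\ee(kz).
\end{equation}
It is holomorphic near $n=0,\dots,N-1$, and $[n]_X=(q)_n\neq0$ there.

5. The three-term relation
\begin{equation}\label{three}
 \frac{[z]_X}{[z]_{X+1}}
 =\frac{\Phi(hz+1+h\,|\,1,1+h)}{\Phi(1+h\,|\,1,1+h)} .
\end{equation}
Indeed, by (\ref{fe}) the two sides have the same multipliers under the
shifts by $X$ and $X+1$, and both equal $1$ at $z=0$. This proves the
relation for irrational $X>0$, and hence for all $X>0$.

6. Separation of zeros and poles. Let $c\geq1$ and $m$ be integers. The order
of $[z]_X$ at a point is the sum of $1_{i\geq0}-1_{j\leq0}$ over its
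representations $z=i+jX$. For the ratio $[z]_X/[z+m]_{X+c}$ the summand
becomes $1_{i\geq0}-1_{i+m-jc\geq0}$. The poles and zeros of this ratio are
therefore real, and
\begin{equation}\label{sep}
 z\leq(m-1)X/c\ \text{ at the poles},\qquad
 z\geq(m+1)X/c\ \text{ at the zeros}.
\end{equation}

7. Equal periods. For $\IM\xi>0$ one has, as in \cite{GK},
\begin{equation*}
 \ln[\xi]_1=\frac{\Li_2(\ee(\xi))-\pi^2/6}{2\pi i}+\xi\ln(1-\ee(\xi)).
\end{equation*}
Hence for all $\xi\notin\Zz$
\begin{align}
\label{dlog}
 d\ln[\xi]_1&=\xi\,d\ln(1-\ee(\xi)),\\
\label{modulus}
 \ln|[\xi]_1|&=\frac1{2\pi}D(\ee(\xi))+\RE\xi\,\ln|1-\ee(\xi)| .
\end{align}

\section{The evolution operator}

The evolution operator is the shift
\begin{equation*}
 (Sf)(X)=f(X-1).
\end{equation*}
We identify sequences which agree for large $X$. A finitely generated module
of sequences over the ring $\Cc\{h\}$ of convergent series is torsion free,
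hence free. So $a$ is regular if and only if some $h^Ca$ lies in a finitely
generated $\Cc\{h\}$-module $V$ with
\begin{equation}\label{criterion}
 SV\subset V,\qquad \Pi(S)V\subset hV,
\end{equation}
where $\Pi$ is a polynomial with simple nonzero roots. In particular,
regularity is preserved by addition and by multiplication by
$X^\alpha\ee(\beta X)g(h)$. For rational $\beta$ the latter operation
multiplies the roots of $\Pi$ by a root of unity.

\paragraph{Reduction to a cube.}
It is enough to treat the sums
\begin{equation}\label{box}
 a(X)=\sum_{0\leq n_1,\dots,n_r<N}q^{Q(n)+w^0\cdot n}
 \prod_{j=1}^r(q)_{n_j}^{d_j},\qquad Q(n)=\tfrac12\,n\cdot An,
\end{equation}
where $A$ is a symmetric integer matrix with even diagonal, $w^0\in\Qq^r$ and
$d_j\in\Zz$.

To see this, note that $|n_j|\leq CN$ in (\ref{sum}) for some integer $C$.
Substitute $n_j=Mn'_j+n^0_j-CN$, where $0\leq n_j^0<M$ and $M$ is a large
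multiple of the denominators of $Q$. Then $0\leq n'_j<N$, and $q^Q$ takes the
form required in (\ref{box}), up to a factor $\ee(\beta X)g(h)$.

Replace each inequality $L\geq0$ defining $\mathcal C$, written with integer
coefficients, by an equation $L=M'm+m^0$. Here $0\leq m<N$ is a new variable,
$0\leq m^0<M'$, and $M'$ is a large constant. Replace each $(q)_{L_i}$ by
$(q)_m$, with a new variable $0\leq m<N$ and the equation $L_i=m$. Finally,
impose each of these equations, say $E=0$, by the factor
\begin{equation*}
 \frac1{M''N}\sum_{j^0=0}^{M''-1}\ \sum_{j=0}^{N-1}q^{jE+j^0E/(kM'')},
\end{equation*}
where the constant $M''$ is so large that $|E|<M''N$ on the cube. The result
is a finite combination of sums (\ref{box}) with coefficients
$\ee(\beta X)g(h)$, $\beta\in\Qq$.

\paragraph{Deformation.}
Put $K=3+\sum|A_{ij}|+\sum|d_j|$. To each $j$ attach a set $I_j$ of indices
$\beta$ with signs $\epsilon_\beta=\pm1$. It consists of $|d_j|$ indices with
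the sign of $d_j$, of $2K$ auxiliary positive indices, and of $2K$ auxiliary
negative ones. Let $p=(p_\alpha)$ be the collection of complex parameters
$w_j$ and $a_\beta$. Set
\begin{align*}
 F_X(z;p)&=q^{Q(z)+w\cdot z}\prod_j\prod_{\beta\in I_j}
 [z_j+a_\beta]_X^{\epsilon_\beta},\\
 G_j(z;p)&=\ee((Az+w)_j)\prod_{\beta\in I_j}
 (1-\ee(z_j+a_\beta))^{\epsilon_\beta}.
\end{align*}
With $e_j$ the basis vectors, (\ref{shifts}) gives
\begin{equation}\label{Fshift}
 \frac{F_X(z+Xe_j)}{F_X(z)}=\ee(\tfrac12A_{jj}X)\,G_j(z;p),\qquad
 \frac{F_X(z+Ne_j)}{F_X(z)}=G_j(kz;kp).
\end{equation}
Let $\LL$ be the manifold of pairs $(z,p)$ with $k(z_j+a_\beta)\notin\Zz$ and
$G_j(kz;kp)=1$ for all $j$ and $\beta\in I_j$. It does not depend on $X$. On
$\LL$ we define
\begin{equation*}
 u(X)=\sum_{n\in(\Zz/N)^r}F_X(z+n;p),\qquad
 v(X)=\sum_{n\in(\Zz/N)^r}\frac1{F_X(z+n;p^*)} .
\end{equation*}
Here $p^*$ is obtained from $p$ by lowering every $w_j$ by $K$ and every
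auxiliary negative $a_\beta$ by $1$.

Take $z=0$ and $w=w^0$. Since both signs occur in each $I_j$, the $a_\beta$
can tend to zero in such a way that $(z,p)$ stays in $\LL$. By property 4,
\begin{equation}\label{limit}
 u(X)\to a(X)\quad\text{for every }X.
\end{equation}

The equations $G_j(\xi;t)=1$ are algebraic in $\ee(\xi_j)$ and
$\ee(t_\alpha)$. Their Jacobian
$J=\det(\frac1{2\pi i}\partial\ln G_i/\partial\xi_j)$ is not identically
zero: the diagonal entries have poles in separate variables, and the other
entries are constant. So for $t$ outside an algebraic hypersurface in the
$\ee(t_\alpha)$ there is a fixed number $R\geq1$ of solutions
$\xi_\sigma(t)$ modulo $\Zz^r$, all with $J\neq0$. We call such $t$
\emph{generic}. The points $(z,p)\in\LL$ with generic $kp$ are dense. Put
\begin{equation*}
 \Lambda_\sigma(t)=F_1(\xi_\sigma;t),\qquad
 Y_{j,\sigma}=\ee(\xi_{\sigma,j}),\qquad
 Y_{\beta,\sigma}=(1-\ee(\xi_{\sigma,j}+t_\beta))^{\epsilon_\beta}
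 \quad(\beta\in I_j).
\end{equation*}
Differentiating by (\ref{dlog}) and subtracting $\sum\xi_j\,d\ln G_j=0$, we
get
\begin{equation}\label{schlafli}
 d\ln\Lambda_\sigma=\sum_\alpha t_\alpha\,d\ln Y_{\alpha,\sigma}.
\end{equation}

The $R$ branches $\Lambda_\sigma$ are distinct. Indeed, for a suitable
integer $M\geq1$, continuation from $t$ to $t+Me_j$ brings every solution
back to itself and multiplies $\Lambda_\sigma$ by $\ee(M\xi_{\sigma,j})$. If
$\Lambda_\sigma\equiv\Lambda_{\sigma'}$, then $\xi_\sigma-\xi_{\sigma'}$ is
therefore constant. It is then a period of all the $G_j$, and their zeros
show that it lies in $\Zz^r$.

\paragraph{The integrals.}
For $c\geq1$ put $X'=X+c$ and $N'=kX'$. Let $C_m$ be the vertical line
$\RE z=(m-\frac12)X/c$. Define
\begin{equation*}
 \Psi(z,m)=\frac{F_X(z;p)}{F_{X'}(z+m;p^*)},\qquad
 Z_c=X^{-r}\!\!\sum_{0\leq m_j<c}\
 \int_{C_{m_1}\times\dots\times C_{m_r}}\!\!\Psi(z,m)\,dz .
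\end{equation*}
Let $Z_c^l$ be the same expression with the extra factor $q^{z_l}$. By
(\ref{sep}), when $p/X$ is small the poles coming from positive indices lie
to the left of $C_m$, and those from negative indices lie to the right.

From now on $t=hp$, and $\OO=\Cc\{t,h\}$ is the ring of holomorphic germs at
$t=h=0$.

\begin{lemma}\label{L1}
The functions $Z_c$ and $Z_c^l$ belong to $\OO$. The value of $Z_c$ at $h=0$
is the sum over $m$ of the integrals of
\begin{equation*}
 \Psi_0(\xi,m)=F_1(\xi;t)^c\,H(\xi;t)\prod_jG_j(\xi;t)^{-m_j}
\end{equation*}
over $\RE\xi_j=(m_j-\frac12)/c$, where
$H=\prod_j\ee(K\xi_j)\prod_{\beta}(1-\ee(\xi_j+t_\beta))^{-1}$ and $\beta$
runs through the auxiliary negative indices of $I_j$. For $Z_c^l$ one inserts
$\ee(\xi_l)$.
\end{lemma}

\begin{proof}
Substitute $z=\xi\sqrt{XX'}$ and move the contours to the nearby lines
$\RE\xi_j=(m_j-\frac12)/c$, which avoid the integers. By (\ref{three}) and
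(\ref{shifts}), each ratio $[z_j+a_\beta]_X/[z_j+m_j+a_\beta]_{X'}$ is a
product of $c$ functions $\Phi$ with periods close to $1$ and of elementary
factors. It is holomorphic in $(t,h)$, and at $h=0$ it equals
$[\xi_j+t_\beta]_1^c\,(1-\ee(\xi_j+t_\beta))^{-m_j}$. Together with the
Gaussian factor and the change from $p$ to $p^*$, this gives $\Psi_0$.

It remains to bound the integrand for complex $t$ and $h$. The quadratic term
of the Gaussian is exactly $\ee(cQ(\xi))$. In the lower half-plane, the
quadratic terms which (\ref{inv}) contributes to one ratio multiply to
exactly $\ee(c\xi_j^2/2)$. So the integrand is bounded by the exponential of a
piecewise linear function of $\IM\xi$, with slopes continuous in $(t,h)$.

At $t=h=0$ the auxiliary factors cancel in $F_1$ and $G_j$. Since $D$ is
bounded, (\ref{modulus}) gives $|\Psi_0|\asymp|H|\prod|G_j|^{-1/2}$ on the
contour. By the choice of $K$ this decays exponentially, even after
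multiplication by $\ee(\xi_l)$. The integrals therefore converge uniformly
near $t=h=0$.
\end{proof}

The neighbourhood depends on $c$, but the number $K$ does not. This will be
essential below.

\begin{lemma}\label{L2}
Let $kp$ be generic and $X$ large. Denote by $u_\sigma$, $v_\sigma$ the
values of $u$, $v$ at $z=\xi_\sigma(kp)/k$. Then
\begin{equation}\label{res}
 Z_c=\pm N^{-r}\sum_{\sigma=1}^R
 \frac{u_\sigma(X)\,v_\sigma(X+c)}{J(\xi_\sigma(kp);kp)} .
\end{equation}
For small generic $t$,
\begin{equation}\label{res0}
 Z_c|_{h=0}=\sum_{\sigma=1}^R\Lambda_\sigma(t)^c\,\omega_\sigma(t),\qquad
 \omega_\sigma=\pm\frac{H(\xi_\sigma;t)}{J(\xi_\sigma;t)}\neq0 .
\end{equation}
The signs depend only on $r$. The same formulas hold for $Z_c^l$, with
$q^{z_l+n_l}$ inserted in the sum $u_\sigma$ and $Y_{l,\sigma}$ inserted in
(\ref{res0}).
\end{lemma}

\begin{proof}
Write $G_j$ for $G_j(kz;kp)$. By (\ref{Fshift}),
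\begin{equation}\label{periods}
 \Psi(z+Xe_j,m+ce_j)=\Psi(z,m)=G_j\,\Psi(z,m+N'e_j),
\end{equation}
and all the $G_i$ are invariant under both translations. The function
\begin{equation*}
 \vartheta(z,m)=(cz/X-m+\tfrac12)/N'
\end{equation*}
on $\Cc\times\Zz$ is invariant under the first translation and decreases by
$1$ under the second. The union $\mathcal S$ of the $c$ strips
$0\leq\RE\vartheta\leq1$, $0\leq m<c$, is thus a fundamental domain. Its left
boundary $C$ is our contour, and the translations identify its right boundary
with $C$.

By continuity we may assume that the zeros and poles of each $G_j$ are simple
and lie off the boundary. In $\mathcal S^r$ the function $\Psi(z,m)$ has
poles only from negative indices, while $\Psi(z,m+N'e_j)$ has no such poles
in $z_j$. So the poles of $\Psi$ in $z_j$ are simple and are poles of $G_j$.

Replacing $w$ by $w+\mu/k$ multiplies $G_j$ by $\ee(\mu_j)$. Up to a constant
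it multiplies $\Psi$ by $\ee(\mu\cdot\vartheta)$. We average over $\mu$ with
smooth functions $\chi_j(\mu_j)$ supported near $0\in\Cc$. Put
\begin{equation*}
 \hat\chi_j(\vartheta)=\int\chi_j(\mu)\,\ee(\mu\vartheta)\,d^2\mu,\qquad
 \mathcal K_j(\vartheta,G)=
 \int\frac{\chi_j(\mu)\,\ee(\mu\vartheta)}{1-\ee(\mu)G}\,d^2\mu .
\end{equation*}
The function $\mathcal K_j$ is smooth and is holomorphic in $\vartheta$. It
is holomorphic in $G$ outside a small neighbourhood of $G=1$, and vanishes at
$G=\infty$. Moreover,
\begin{equation}\label{jump}
 \mathcal K_j(\vartheta,G)-G\,\mathcal K_j(\vartheta+1,G)
 =\hat\chi_j(\vartheta).
\end{equation}
Evaluate these functions at $(\vartheta_j,G_j)$ and consider
\begin{equation*}
 \mathcal I_j=\int_{C^j\times\mathcal S^{r-j}}\Psi\,
 \hat\chi_1\cdots\hat\chi_j\;
 \bar\partial\mathcal K_{j+1}\wedge\dots\wedge\bar\partial\mathcal K_r
 \wedge dz .
\end{equation*}
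For $j<r$ the integrand is $d\Omega$, where $\Omega$ has $\mathcal K_{j+1}$
in place of $\bar\partial\mathcal K_{j+1}$. The form $\Omega$ is smooth,
because the poles of $\Psi$ are cancelled. Apply Stokes' formula. By
(\ref{periods}) and (\ref{jump}), the opposite faces in the directions
$i>j+1$ cancel, and those in the direction $j+1$ give
$\pm\mathcal I_{j+1}$.

To justify this at infinity we check that $\Omega$, $d\Omega$ and the
boundary terms are integrable. Up to arbitrarily slow exponential growth,
\begin{equation*}
 |\mathcal K_i|\lesssim|G_i|^{-\RE\vartheta_i},\qquad
 |\bar\partial\mathcal K_i|\lesssim|G_i|^{-\RE\vartheta_i}(1+1/\varrho_i),
\end{equation*}
where $\varrho_i$ is the distance from $z_i$ to the zeros and poles of $G_i$.
In $|\Psi|\prod|G_i|^{-\RE\vartheta_i}$ the cross terms of the Gaussian
cancel, so this is a product of functions of one variable. Their
singularities are $O(\varrho_i^{-b})$ with $b<1$, since
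$0<\RE\vartheta_i<1$ at the singular points. Their exponential rates at
$\pm i\infty$ are affine in $\RE z_i$ and, by (\ref{periods}), the same on
both boundaries. So they decay as they do on $C$, and integrability follows.

Thus $\mathcal I_r=\pm\mathcal I_0$. The integral $\mathcal I_r$ is the
average of $X^rZ_c$. By the Cauchy--Pompeiu formula,
$\bar\partial\mathcal K_j$ is a constant multiple of
$\chi_j(\mu_j)\ee(\mu_j\vartheta_j)\,d\bar\mu_j$, taken at
$\mu_j=-\frac1{2\pi i}\ln G_j$. Changing variables from $z$ to $\mu$, we find
that $\mathcal I_0$ is the average of $\pm\sum\Psi/(k^rJ)$ over the solutions
of $G_1=\dots=G_r=1$ in $\mathcal S^r$. The $\chi_j$ are arbitrary, so the
averaged functions coincide.

Modulo the translations (\ref{periods}), the solutions are represented exactly
once by
\begin{equation*}
 z=\xi_\sigma/k+n,\qquad z+m=\xi_\sigma/k+n',\qquad
 n\in(\Zz/N)^r,\quad n'\in(\Zz/N')^r .
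\end{equation*}
This gives (\ref{res}). The function $\Psi_0$ has all the properties used,
with $X=N'=k=1$, which gives (\ref{res0}). The insertions are invariant under
the translations and do not affect the argument.
\end{proof}

\paragraph{The difference equation.}
Consider sequences of meromorphic functions on $\LL$, defined for large $X$
on each bounded set of $p$. They form a vector space over the fraction field
$\Ff$ of $\OO$. The operator $S$ acts on this space, and so do the shifts
$T_\alpha\colon p_\alpha\mapsto p_\alpha+1$. All these operators commute. On
$\Ff$ they act by
\begin{equation*}
 S\colon(t,h)\mapsto\frac{(t,h)}{1-h},\qquad
 T_\alpha\colon t_\alpha\mapsto t_\alpha+h .
\end{equation*}
The shift $T_l$ of $w_l$ inserts $q^{z_l+n_l}$ in the sum $u$.

Let $\UU$ be the $\OO$-module generated by all $S^iu$ and $S^iT_lu$ with
$i\geq0$. To $f\in\UU$ assign the $R$ functions
\begin{equation}\label{embed}
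 N^{-r}\sum_\sigma
 \frac{f_\sigma(X)\,v_\sigma(X+j)}{J(\xi_\sigma(kp);kp)},\qquad j=1,\dots,R .
\end{equation}
By Lemmas \ref{L1} and \ref{L2} they lie in $\OO$. For $f=S^iu$,
$0\leq i<R$, they form a matrix whose value at $h=0$ is
$\pm(\sum_\sigma\Lambda_\sigma^{i+j}\omega_\sigma)$. Its determinant
$\Delta\in\OO$ satisfies $\Delta(t,0)\not\equiv0$, because the
$\Lambda_\sigma$ are distinct.

Where $\Delta\neq0$, the square matrix $(v_\sigma(X+j))$ is therefore
invertible. If the functions (\ref{embed}) vanish, then $f$ vanishes on a
dense subset of $\LL$. So (\ref{embed}) embeds $\UU$ into $\OO^R$. Since
$\OO$ is Noetherian,
\begin{equation}\label{fg}
 \UU\ \text{ is a finitely generated $\OO$-module, and }\ S\UU\subset\UU .
\end{equation}
In particular $u$ satisfies a monic difference equation in $X$ with
coefficients in $\OO$. By (\ref{limit}), $a(X)$ satisfies one with
coefficients in $\Cc\{h\}$. This answers the first question.

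The space $\mathcal M=\Ff\,\UU$ has the basis $u,Su,\dots,S^{R-1}u$. Let
$\PP(S)u=0$ be the monic equation of order $R$ over $\Ff$, with coefficients
written on the left. They lie in $\OO[1/\Delta]$, and (\ref{res0}) shows that
\begin{equation}\label{symbol}
 \PP(x)|_{h=0}=\prod_\sigma(x-\Lambda_\sigma(t)).
\end{equation}

Put $s_\alpha=\ee(t_\alpha)$. Shifting $n_j$ in the periodic sum $u$, and
using (\ref{shifts}), we obtain
\begin{equation}\label{rel}
\begin{gathered}
 \prod_{\epsilon_\beta=-1}(1-s_\beta T_j)\,u
 =q^{A_{jj}/2}s_j\prod_iT_i^{A_{ji}}
 \prod_{\epsilon_\beta=1}(1-qs_\beta T_j)\,u,\\
 T_\beta u=(1-qs_\beta T_j)u\ \ (\epsilon_\beta=1),\qquad
 T_\beta^{-1}u=(1-s_\beta T_j)u\ \ (\epsilon_\beta=-1),
\end{gathered}
\end{equation}
where $\beta\in I_j$. So $\mathcal M$ is stable under each $T_\alpha$ or its
inverse, and hence under both, being finite-dimensional. By Lemma \ref{L2},
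the matrix of $T_\alpha$ is regular at the points $(t,0)$ with $t$ generic
and $\Delta\neq0$, and has the nonzero eigenvalues $Y_{\alpha,\sigma}(t)$
there.

\section{The main derivation}

We now turn to the second question. Formula (\ref{symbol}) describes $S$ at
$h=0$ for fixed generic $t$. We need it for fixed $p$, that is, for $t$ of
the order of $h$. We shall pass from one regime to the other through
$|t|=|h|^\rho$, $0<\rho<1$.

\paragraph{Restriction to a plane.}
Let $W\subset\mathcal M$ be the span of all shifts $T^\mu u$ over the field
$\Qq(q,s_\alpha)$. It is finite-dimensional, by the counting argument of Wilf
and Zeilberger \cite{WZ}, which runs as follows. Fix $\alpha$. The functions
$T_\alpha^iF_X(z+m)/F_X(z)$ with $0\leq i,m_j<M$ are rational in the
$q^{z_j}$ and lie in a space of dimension $O(M^r)$. There are $M^{r+1}$ of
them, so for large $M$ they satisfy a linear relation, with coefficients
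$c_{i,m}$. Multiply it by $q^{\mu\cdot z}F_X(z)$, $\mu\in\Zz^r$, and sum over
the period. This gives $\sum c_{i,m}q^{-\mu\cdot m}\,T_\alpha^iT^\mu u=0$,
which is nontrivial for a suitable $\mu$. Applying $T^{-\mu}$, we get an
equation for $u$ in $T_\alpha$ alone.

Choose a basis of $W$ consisting of shifts of $u$. Let $\mathcal D(q,s)$ be a
common denominator of the matrices of the $T_\alpha^{\pm1}$. Call an integer
vector $\nu=(\nu_\alpha)$ \emph{admissible} if $\Delta(\theta\nu,0)\not
\equiv0$, the point $\theta\nu$ is generic for almost all $\theta$, and the
monomials in the $s_\alpha$ which occur in $\mathcal D$ stay distinct under
$s_\alpha=s^{\nu_\alpha}$. All $\nu$ outside a hypersurface are admissible.

For admissible $\nu$ the matrices of $S$ and of
$T=\prod T_\alpha^{\nu_\alpha}$ can be restricted to the plane $t=\theta\nu$.
Put $s=\ee(\theta)$. We obtain a space $\mathcal M_\nu$ over the fraction
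field of $\Cc\{\theta,h\}$, with commuting operators $S$ and $T$, where
$T\theta=\theta+h$. We also obtain a space $W_\nu$ over $\Qq(q,s)$ with the
operator $T$, and a map $W_\nu\to\mathcal M_\nu$ which commutes with $T$ and
sends $u$ to $u$. Let $P(T)u=0$ be the equation of least order for $u$ in
$W_\nu$, with coefficients in $\Zz[q,s]$.

The functions $Y_\sigma=\prod_\alpha Y_{\alpha,\sigma}^{\nu_\alpha}$ are
algebraic in $s$, and (\ref{schlafli}) becomes
\begin{equation}\label{schl2}
 d\ln\Lambda_\sigma=\theta\,d\ln Y_\sigma .
\end{equation}
Hence $\Lambda_\sigma$ is a Puiseux series of the form
\begin{equation}\label{puis}
 \Lambda_\sigma(\theta)=\Lambda_\sigma(0)\,\hat\Lambda_\sigma(\theta),\qquad
 \Lambda_\sigma(0)\in\Cc^\times,\qquad\hat\Lambda_\sigma=1+O(\theta).
\end{equation}
By (\ref{res0}), the $\Lambda_\sigma(t)$ are roots, at $h=0$, of the monic
equation over $\OO$ given by (\ref{fg}). So the limits $\Lambda_\sigma(0)$,
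for all admissible $\nu$ together, form a finite set $\Sigma$. Put
\begin{equation*}
 \Pi(x)=\prod_{\lambda\in\Sigma}(x-\lambda).
\end{equation*}

\paragraph{Newton polygons.}
Fix an irrational $\rho\in(0,1)$. Give series in $\theta$ and $h$ the
nonarchimedean absolute value which is trivial on $\Cc$ and has $|h|=1/2$,
$|\theta|=|h|^\rho$. Let $E$ be the union over $n$ of the completions of
$\Cc(\theta^{1/n},h^{1/n})$. Distinct monomials have distinct absolute
values. The field $E$ is henselian with residue field $\Cc$ and divisible
value group, so it is algebraically closed. The binomial series extend $S$
and $T$ to $E$. If $U$ is either of them, then
\begin{equation*}
 |Uf-f|\leq\delta_U|f|,\qquad\delta_S=|h|,\quad\delta_T=|h/\theta| .
\end{equation*}

We need the usual facts on twisted polynomials, in the style of
\cite[Ch.~6]{Ke}. For $L\in E[U]$ and $\mu\in E^\times$ write
$L=\sum b_i\nabla^i$, where $\nabla=\mu^{-1}U-1$. The \emph{radii of $L$ at
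$\mu$} are the numbers $\max(|x|,\delta_U)$, where $x$ runs through the roots
of $\sum b_ix^i$.

(i) One has $\nabla f-f\nabla=(Uf-f)(\nabla+1)$. So for $\varrho>\delta_U$
the norm $|L|_\varrho=\max|b_i|\varrho^i$ is multiplicative, and its graded
ring is commutative. The radii of a product are thus those of the factors
taken together. The norm does not change if $\mu$ is multiplied by $1+c$ with
$|c|\leq\varrho$, $|c|<1$.

(ii) A finite-dimensional space with a bijective semilinear operator $U$ has
a cyclic vector. The radii of its minimal equation depend only on the module,
and they are additive in exact sequences. Indeed, up to a factor independent
of $\varrho$, the norm $|L|_\varrho$ is the norm of the Dieudonn\'e
determinant of $U-\mathsf U$, where $\mathsf U$ is the matrix of the operator
in any basis.

(iii) For $\delta_U<\varrho\leq1$, Hensel's lemma in the noncommutative form
\cite[Theorem 2.2.2]{Ke} gives $L=L_1L_2$, where $L_1$ carries exactly the
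radii less than $\varrho$. Suppose that some, but not all, of the radii of a
module are less than $\varrho$. Then the largest submodule with all radii
less than $\varrho$ is nonzero and proper. It is stable under the other
operator $U'$, provided that $|U'(\mu)/\mu-1|<\varrho$.

\begin{lemma}\label{L3}
Let $\mathcal M'$ be an irreducible subquotient of
$\mathcal M_\nu\otimes E$ under $S$ and $T$. There are $\mu,y\in E^\times$
with
\begin{equation}\label{flat}
 T(\mu)/\mu=S(y)/y,
\end{equation}
such that on $\mathcal M'$ all radii of $S$ at $\mu$ equal $\delta_S$ and all
radii of $T$ at $y$ equal $\delta_T$.
\end{lemma}

\begin{proof}
Let $m=\dim\mathcal M'$. By (iii) with $\varrho=1$, for each of the two
operators there is a monomial at which all its radii are less than $1$.
Choose $\mu$ and $y$ with these leading monomials, so that $\mu^m$ and $y^m$
are the determinants of the matrices of $S$ and $T$ in some basis. Since
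$ST=TS$, the two sides of (\ref{flat}) have the same $m$-th power. Both are
close to $1$, so they are equal.

We may therefore replace $S$, $T$ by the commuting operators $\mu^{-1}S$,
$y^{-1}T$, and assume that $\mu=y=1$. Let $L=\sum b_i(U-1)^i$, $b_m=1$, be the
equation of a cyclic vector for $U$. Suppose that its largest radius
$\varrho$ exceeds $\delta_U$; we know that $\varrho<1$. In the cyclic basis
the determinant of $U$ is $1-b_{m-1}+b_{m-2}-\dots$. It differs from $1$ by
at most $\delta_U$, since a change of basis multiplies it by a factor
$U(g)/g$. Hence $|b_{m-1}|\leq\max(\delta_U,\varrho^2)<\varrho$.

Take a root $c$ of $\sum b_ix^i$ with $|c|=\varrho$. The sum of the roots is
smaller than $\varrho$, so they do not all lie at distance less than
$\varrho$ from $c$. Now (iii), applied at $1+c$, contradicts irreducibility.
\end{proof}

The next lemma says that $y$ has no quantum corrections within this accuracy.
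The reason is that the classical equations become exact at roots of unity.

\begin{lemma}\label{L4}
For some $\sigma$ one has $|y/Y_\sigma-1|\leq\delta_T$.
\end{lemma}

\begin{proof}
Write $\delta=\delta_T$. The space $\mathcal M_\nu\otimes E$ is the sum of
the $T$-modules generated by the $S^iu$, and $S$ moves $y$ by a relative
amount at most $|h|$. So by (ii), $P$ has a radius $\delta$ at $y$. Put
$\tau=s-1$ and $\eta=q-1$. By (i) we may truncate $y$ to a finite sum of
monomials in $\tau^{1/n}$ and $\eta^{1/n}$.

Expand $y^{\pm1}$, the $Y_\sigma^{\pm1}$ and the coefficients $b_i$ of $P$ at
$y$ in these monomials. All numerical coefficients lie in one finitely
generated ring containing $1/n$; for the $Y_\sigma$ this is Eisenstein's
theorem. By Cassels' theorem \cite{Ca}, for infinitely many primes $\ell$
such a ring embeds into $\Zz_\ell$, with any prescribed finite set of nonzero
elements becoming units. We prescribe the leading coefficients of the series
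just listed and of the $y/Y_\sigma-1$, when these are nonzero.

Now specialize $q$ to a primitive $\ell$-th root of unity $\zeta$. We work in
the completion of $\Qq_\ell(\zeta)(\eta^{1/n},\tau^{1/n})$, where
\begin{equation*}
 |\eta|=|h|,\qquad|\tau|=|h|^\rho,\qquad
 |\ell|=|h|^{\ell-1}\leq\delta^{\ell-1}.
\end{equation*}
The specialization commutes with $T$ and preserves the absolute values of the
prescribed series. In particular $P$ still has a radius $\delta$ at $y$. Fact
(i) remains valid in the new field.

For large $\ell$ the matrices defining $W$ can be specialized to $q=\zeta$.
There the $T_\alpha^\ell$ are linear operators commuting with everything. The
first relation in (\ref{rel}) has the form $g(T_j)u=s_jf(T_j)u$, where we
suppress the other $T_i$. Since $T_js_j=qs_jT_j$, iteration gives
\begin{equation*}
 \prod_{i=0}^{\ell-1}g(q^{-i}T_j)\,u
 =s_j^\ell\prod_{i=0}^{\ell-1}f(q^iT_j)\,u .
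\end{equation*}
At $q=\zeta$ this is the classical equation $G_j=1$, cleared of denominators,
for the operators $T_i^\ell$ and the parameters $s_\alpha^\ell$. The other
relations give
$T_\beta^{\epsilon_\beta\ell}u=(1-s_\beta^\ell T_j^\ell)u$. These identities
hold on all of the specialized $W$, which is generated by $u$. So the
eigenvalues of $T^\ell$ are among the classical values $Y_\sigma(s^\ell)$,
and a power of $\prod_\sigma(T^\ell-Y_\sigma(s^\ell))$ kills $u$ in the
specialized $W_\nu$.

For large $\ell$ the polynomial $P$ remains the minimal equation of $u$, so
it divides this power on the right. By (i), some factor
$T^\ell-Y_\sigma(s^\ell)$ has a radius $\delta$ at $y$. Put
$\mathsf N f=\prod_{i=0}^{\ell-1}T^i(f)$. Then
$T^\ell=\mathsf Ny\,(1+\nabla)^\ell$, where $\nabla=y^{-1}T-1$. The
intermediate binomial coefficients are divisible by $\ell$, and therefore
\begin{equation}\label{norm}
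 |Y_\sigma(s^\ell)/\mathsf Ny-1|\leq\delta^\ell .
\end{equation}

We compare both terms with $\ell$-th powers. First,
\begin{equation*}
 \mathsf N\tau=s^\ell-1=\tau^\ell(1+O(\delta^{\ell-1})).
\end{equation*}
The series $Y_\sigma(s^\ell)$ is obtained from $Y_\sigma$ by the substitution
$\tau^{1/n}\mapsto\mathsf N(\tau^{1/n})$. Its coefficients lie in
$\Zz_\ell$, so it equals $Y_\sigma^\ell(1+O(\delta^{\ell-1}))$.

Second, $\mathsf N(f+g)-\mathsf Nf-\mathsf Ng$ is a sum of traces of products
of $\ell$ shifts of $f$ and $g$. The trace
\begin{equation*}
 \sum_{i=0}^{\ell-1}T^i=\sum_{i=0}^{\ell-1}\binom{\ell}{i+1}(T-1)^i
\end{equation*}
has norm at most $\delta^{\ell-1}$. Applying this to the monomials of $y$, we
get $\mathsf Ny=y^\ell(1+O(\delta^{\ell-1}))$.

Thus (\ref{norm}) gives $|(y/Y_\sigma)^\ell-1|\leq\delta^{\ell-1}$. If
$|y/Y_\sigma-1|=\varrho>\delta$, the left side equals $\varrho^\ell$. There
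are finitely many $\sigma$, and their values of $\varrho$ do not depend on
$\ell$. Letting $\ell\to\infty$ proves the lemma.
\end{proof}

Let $\ord$ be the valuation on $\Ff$ given by the order of vanishing at
$t=h=0$, extended in any way to the algebraic closure. It is the order in $h$
at fixed general $p$.

\begin{lemma}\label{L5}
Every root $x$ of the commutative polynomial $\PP(x)$ satisfies
$\ord(x-\lambda)\geq1$ for some $\lambda\in\Sigma$.
\end{lemma}

\begin{proof}
Take $\mu$, $y$, $\sigma$ as in the last two lemmas. By (\ref{flat}) and
(\ref{schl2}),
\begin{equation*}
 \frac{T(\mu)}{\mu}=1+h\theta\,\partial_\theta\ln Y_\sigma+O(h^2/\theta)
 =\frac{T(\hat\Lambda_\sigma)}{\hat\Lambda_\sigma}+O(h^2/\theta).
\end{equation*}
Write $\mu/\hat\Lambda_\sigma$ as a monomial times the exponential of a small
series. To leading order, $T-1$ multiplies $\theta^ah^b$ by $ah/\theta$. So
the monomial does not contain $\theta$, and the terms of the series which
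contain $\theta$ are $O(h)$. Thus
\begin{equation}\label{kappa}
 \mu=\kappa(h)\,\hat\Lambda_\sigma(\theta)\,(1+O(h)),\qquad
 \kappa(h)=c_0h^{b_0}\exp\sum_{0<b<1}c_bh^b ,
\end{equation}
and $\kappa$ is determined by $\mathcal M'$. At most $R$ functions $\kappa$
occur, and the Galois group of the roots of $h$ permutes them. So the
exponents $b$ have denominators at most $R$, and $b\leq1-1/R$.

We claim that the set of functions $\kappa$ does not depend on $\rho$. Fix
one which occurs for some $\rho$. Let $d(\rho)$ be the smallest radius of
$\PP$ at the points $\kappa\hat\Lambda_1,\dots,\kappa\hat\Lambda_R$. It is
computed from finitely many quotients of fixed power series in
$\theta^{1/n}$ and $h^{1/n}$, so it extends to a continuous function on
$(0,1)$. If $\kappa$ occurs at an irrational $\rho$, then $d(\rho)=|h|$. If
it does not, then (\ref{kappa}) gives $d(\rho)\geq|h|^{1-1/R}$, since a power
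of $h$ cannot cancel against powers of $\theta$. By continuity the same
alternative holds for all $\rho$.

Now let $\rho$ be small. By (\ref{symbol}), $\PP$ has a radius at most
$|h|^{1-C\rho}$ at each $\Lambda_\sigma(\theta)$, with $C$ independent of
$\rho$. The mutual distances of these $R$ points are at least $|h|^{C\rho}$.
So they account for all the subquotients, and comparison with (\ref{kappa})
shows that every $\kappa$ is one of the constants $\Lambda_\sigma(0)$.

By (\ref{puis}) it follows, for every irrational $\rho$, that each $\mu$ lies
within $|h|^\rho$ of $\Sigma$. At a constant point the twisted and the
commutative expansions of $\PP$ agree. So the roots $x_1,\dots,x_R$ of $\PP$
on our plane satisfy $|\Pi(x_i)|\leq|h|^\rho$. Let $g_j\in\Ff$ be the $j$-th
elementary symmetric function of the $\Pi(x_i)$. Letting $\rho\to1$, we see
that $g_j$ has order at least $j$ on the plane $t=\theta\nu$. This holds for
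every admissible $\nu$, so $\ord g_j\geq j$. Hence $\ord\Pi(x_i)\geq1$, and
the roots of $\Pi$ are simple.
\end{proof}

\paragraph{End of the proof of Theorem \ref{T1}.}
Let $m_\lambda$ be the number of roots of $\PP$ close to $\lambda$, and put
$\PP_0(x)=\prod(x-\lambda)^{m_\lambda}$. By Lemma \ref{L5},
\begin{equation*}
 \frac{\PP(x)}{\PP_0(x)}=1+\sum_\lambda\sum_{i=1}^{m_\lambda}
 \frac{e_{\lambda,i}\,h^i}{(x-\lambda)^i},\qquad\ord e_{\lambda,i}\geq0 .
\end{equation*}
The vectors
\begin{equation*}
 f_{\lambda,i}=h^i\,\frac{\PP_0(S)}{(S-\lambda)^i}\,u,\qquad
 1\leq i\leq m_\lambda,
\end{equation*}
form a basis of $\mathcal M$. Let $\Gamma$ be their span over the valuation
ring of $\ord$. It contains
$f_{\lambda,0}=\PP_0(S)u=-\sum e_{\lambda',i}f_{\lambda',i}$. Since
\begin{equation*}
 Sf_{\lambda,i}=(1-h)^{-i}(\lambda f_{\lambda,i}+hf_{\lambda,i-1}),
\end{equation*}
we have $S\Gamma\subset\Gamma$ and $\Pi(S)\Gamma\subset h\Gamma$.

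The coefficients here may have poles at the value of $p$ which we need. To
remove them, consider the Noetherian ring $\mathcal A=\OO[t/h]=\OO[p]$. It has
$\mathcal A/h\mathcal A=\Cc[p]$, and its localization at the prime $h$ is the
valuation ring of $\ord$. Put
\begin{equation*}
 \Gamma'=\Gamma\cap\mathcal A[1/h]\,\UU .
\end{equation*}
The map (\ref{embed}) sends $\Gamma'$ into $\mathcal A[1/h]^R$, with orders
bounded below. So it embeds $\Gamma'$ into $h^{-C}\mathcal A^R$, and
$\Gamma'$ is finitely generated over $\mathcal A$. Also $\Gamma'$ contains
some $h^Cu$ and satisfies $S\Gamma'\subset\Gamma'$ and
$\Pi(S)\Gamma'\subset h\Gamma'$.

The elements of $\Gamma'$ are combinations of the $S^iu$ and $S^iT_lu$ with
coefficients holomorphic in $p$. We may therefore pass to the limit
(\ref{limit}). The limits form a finitely generated $\Cc\{h\}$-module $V$,
which contains $h^Ca$ and satisfies (\ref{criterion}). Theorem \ref{T1} is
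proved.

\section{Conclusion}

It remains to draw the quasiclassical consequences stated in Theorem
\ref{T2}. Intersect $V$ with the span of the $S^ia$ over $\Cc\{h\}[1/h]$.
This preserves (\ref{criterion}), so we may assume that the components of $x$
in (\ref{system}) are combinations of shifts of $a$. Let $\mathcal E$ consist
of the inverses of the eigenvalues of $B(0)$.

We use the classical existence theorem for difference equations, which goes
back to Birkhoff; see \cite{Im} and \cite[Ch.~7--9]{PS}. If $B$ is
holomorphic at $0$ and $B(0)$ is invertible and diagonalizable, then
(\ref{system}) has a fundamental matrix
\begin{equation*}
 \mathcal Y(X)\bigoplus_{\lambda\in\mathcal E}\lambda^XX^{C_\lambda}.
\end{equation*}
Here the $C_\lambda$ are constant matrices, and as $X\to+\infty$ the matrix
$\mathcal Y(X)$ is asymptotic to an invertible matrix of Laurent series in
$1/X$.

Expanding $x$ in this basis gives (\ref{nilsson}). If the series of some
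$f_\lambda$ vanishes, then so do those of its shifts. The whole
$\lambda$-component of $x$ is then zero, and $f_\lambda=0$. This proves the
first statement. It also shows that $\limsup|a(X)|^{1/X}$ is the largest
$|\lambda|$ with $f_\lambda\neq0$.

Up to roots of unity, the numbers $1/\lambda$ are among the limits
$\Lambda_\sigma(0)$. Put $x_\beta=\ee(\xi_{\sigma,j}+t_\beta)$ for
$\beta\in I_j$. For real $\theta$, formula (\ref{modulus}) and the equations
$G_j=1$ give
\begin{equation*}
 \ln|\Lambda_\sigma(\theta)|
 =\frac1{2\pi}\sum_\beta\epsilon_\beta D(x_\beta)+\theta\ln|Y_\sigma| .
\end{equation*}
The last term tends to zero with $\theta$. The $x_\beta$ tend to algebraic
numbers or to infinity, and $D$ is continuous on the sphere and vanishes at
$0$, $1$, $\infty$. Since $A$ is symmetric, the same equations give, modulo
torsion,
\begin{equation*}
 \sum_\beta\epsilon_\beta\,x_\beta\wedge(1-x_\beta)=s\wedge Y_\sigma .
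\end{equation*}
Apply the homomorphism which takes the leading coefficient of a Puiseux
series in $s-1$. It kills the right side and the terms with
$x_\beta\to0,1,\infty$. The remaining terms show that
$2\pi\ln|\Lambda_\sigma(0)|$ is a Bloch volume. This proves the second
statement.

For the third, write $B(1/X)-B(0)=\int_0^\infty\hat B(\tau)e^{-X\tau}d\tau$.
The matrix $\hat B$ is entire of exponential type, because $B$ is
holomorphic. For large $X_0$ the series
$f(\zeta)=\sum_{X\geq X_0}x(X)e^{X\zeta}$ converges in a left half-plane and
satisfies
\begin{equation*}
 (e^\zeta-B(0))\,f(\zeta)=\int_{-\infty}^\zeta\hat B(\zeta-\tau)f(\tau)\,d\tau
 -x(X_0-1)\,e^{X_0\zeta}.
\end{equation*}
This is a Volterra equation with an entire kernel. Its solution continues
along every path on which $e^\zeta-B(0)$ is invertible. Multiplication of $x$
by $b(1/X)$ acts on $f$ by differentiations and by an integral operator of
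the same kind. Putting $z=e^\zeta$ completes the proof of Theorem \ref{T2}.

In \cite{F2} the classical dilogarithm and the $Y$-system arise from the
stationary phase approximation. Here they arise from the exact formula
(\ref{res0}), as the eigenvalues of the evolution operator at $N=\infty$.
This is why no contour of steepest descent had to be found.

Finally, we state what has not been proved. The set $\mathcal E$ comes from
limits of solutions of the deformed equations $G_j=1$. We have not shown that
those limits which contribute to a topological invariant come from flat
connections on the manifold. Nor have we shown that the geometric connection
contributes, or that the powers $\alpha$ are rational. So the volume
conjecture is not settled here, and neither is the identification of the
phases in Witten's conjecture.

\begin{thebibliography}{99}

\bibitem{An} J.~E.~Andersen, The Witten--Reshetikhin--Turaev invariants of
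finite order mapping tori I, J. Reine Angew. Math. 681 (2013).

\bibitem{AHL} J.~E.~Andersen, L.~Han, Y.~Li, W.~E.~Misteg{\aa}rd, D.~Sauzin,
S.~Sun, A proof of Witten's asymptotic expansion conjecture for WRT
invariants of Seifert fibered homology spheres, preprint (2025).

\bibitem{AK} J.~E.~Andersen, R.~Kashaev, A TQFT from quantum Teichm\"uller
theory, Comm. Math. Phys. 330 (2014).

\bibitem{Ca} J.~W.~S.~Cassels, An embedding theorem for fields, Bull.
Austral. Math. Soc. 14 (1976).

\bibitem{CM} L.~Charles, J.~March\'e, Knot state asymptotics I, II, Publ.
Math. IH\'ES 121 (2015).

\bibitem{CY} Q.~Chen, T.~Yang, Volume conjectures for the
Reshetikhin--Turaev and the Turaev--Viro invariants, Quantum Topol. 9 (2018).

\bibitem{Di} T.~Dimofte, Complex Chern--Simons theory at level $k$ via the
3d--3d correspondence, Comm. Math. Phys. 339 (2015).

\bibitem{F1} L.~D.~Faddeev, Discrete Heisenberg--Weyl group and modular
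group, Lett. Math. Phys. 34 (1995).

\bibitem{F2} L.~D.~Faddeev, Volkov's pentagon for the modular quantum
dilogarithm, Funct. Anal. Appl. 45 (2011); arXiv version, January 2012.

\bibitem{G1} S.~Garoufalidis, Chern--Simons theory, analytic continuation and
arithmetic, Acta Math. Vietnam. 33 (2008).

\bibitem{G2} S.~Garoufalidis, $q$-terms, singularities and the extended Bloch
group, preprint (2007).

\bibitem{GK} S.~Garoufalidis, R.~Kashaev, Evaluation of state integrals at
rational points, Commun. Number Theory Phys. 9 (2015).

\bibitem{GL} S.~Garoufalidis, T.~T.~Q.~L\^e, The colored Jones function is
$q$-holonomic, Geom. Topol. 9 (2005).

\bibitem{GRW} S.~Garoufalidis, D.~Radchenko, C.~Wheeler, Real quadratic
fields and finite quantum dilogarithms II: traces of quantum modular
cocycles, arXiv:2611.12257.

\bibitem{GZ} S.~Garoufalidis, D.~Zagier, Knots, perturbative series and
quantum modularity, SIGMA 20 (2024).

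\bibitem{Im} G.~K.~Immink, Asymptotics of Analytic Difference Equations,
Lecture Notes in Math. 1085, Springer, 1984.

\bibitem{Je} L.~C.~Jeffrey, Chern--Simons--Witten invariants of lens spaces
and torus bundles, and the semiclassical approximation, Comm. Math. Phys. 147
(1992).

\bibitem{Ka} R.~M.~Kashaev, The hyperbolic volume of knots from the quantum
dilogarithm, Lett. Math. Phys. 39 (1997).

\bibitem{Kz} N.~M.~Katz, Nilpotent connections and the monodromy theorem,
Publ. Math. IH\'ES 39 (1970).

\bibitem{Ke} K.~S.~Kedlaya, $p$-adic Differential Equations, Cambridge
University Press, 2010.

\bibitem{KM} R.~Kirby, P.~Melvin, The 3-manifold invariants of Witten and
Reshetikhin--Turaev for $sl(2,\Cc)$, Invent. Math. 105 (1991).

\bibitem{MM} H.~Murakami, J.~Murakami, The colored Jones polynomials and the
simplicial volume of a knot, Acta Math. 186 (2001).

\bibitem{Oh} T.~Ohtsuki, On the asymptotic expansion of the Kashaev invariant
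of the $5_2$ knot, Quantum Topol. 7 (2016).

\bibitem{PS} M.~van der Put, M.~F.~Singer, Galois Theory of Difference
Equations, Lecture Notes in Math. 1666, Springer, 1997.

\bibitem{RW} D.~Radchenko, C.~Wheeler, Real quadratic fields and finite
quantum dilogarithms I, arXiv:2609.21892.

\bibitem{WZ} H.~S.~Wilf, D.~Zeilberger, An algorithmic proof theory for
hypergeometric (ordinary and ``$q$'') multisum/integral identities, Invent.
Math. 108 (1992).

\bibitem{Wi} E.~Witten, Quantum field theory and the Jones polynomial, Comm.
Math. Phys. 121 (1989).

\end{thebibliography}

\end{document}
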